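\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\wt}[1]{\overline{#1}}
\newcommand{\msc}[1]{\mathscr{#1}}
\newcommand{\Wh}{{\rm Wh}_\psi}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Int}{{\rm Int}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\der}{{\rm der}}
\newcommand{\tors}{{\rm tors}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\angb}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Character and Whittaker space of theta representations]{Character and Whittaker space of theta representations in every residual characteristic}
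\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 22E50, 11F72}
\keywords{covering groups, theta representations, Whittaker functionals, characters, trace formula}

\begin{abstract}
For a theta representation of an $n$-fold Brylinski--Deligne cover of a split $p$-adic group, we determine the dimension of the Whittaker space, averaged over the Whittaker data. There is no condition on $n$ or $p$, and no average is needed if the center is connected. For $p\nmid n$ the formula counts free Weyl orbits. For $p\mid n$ each orbit is weighted by the $p$-adic absolute value of a Weyl denominator, which gives a $p$-adic form of the Verlinde formula. We deduce this from a closed formula for the Harish-Chandra character of the theta representation, valid after a central enlargement of the group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

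Let $F$ be a finite extension of $\Q_p$ containing $\mu_n$, and let $\wt G$ be an $n$-fold Brylinski--Deligne cover of a split reductive group $G$ over $F$. In \cite{Ga2,Ga3}, Gao proposed that for suitable covers the Whittaker dimensions of the constituents of an unramified genuine principal series $I(\chi)$ are multiplicities in a permutation representation $\sigma^{\msc X}$ of the Weyl group on the finite set $\msc X=Y/Y_{Q,n}$.

Both papers assume that the cover is tame, that is, $p\nmid n$. A cover of degree $n>1$ over a number field always has places where this fails, and the space of global Whittaker functionals depends on those places too. This leads to the following question.
\begin{enumerate}
\item[$\bullet$] What takes the place of $\sigma^{\msc X}$ when $p$ divides $n$?
\end{enumerate}
We answer it for the theta representations, the covering analogues of the trivial representation, for all split groups and all covers.

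\subsection{Background and motivation}
For tame covers of ${\rm GL}_r$, Kazhdan and Patterson \cite{KP1} showed that the Whittaker dimension of a theta representation is a number of free Weyl orbits. This was extended to many tame covers of other groups in \cite{Ga1,Ga2,GGK}. Recent work on wavefront sets and genericity \cite{KOW,Kar} is also confined to tame covers. These arguments use the explicit scattering matrix or the pro-$p$ Iwahori--Hecke algebra, and neither has its usual form when $p\mid n$.

For ${\rm GL}_r$ there is a second route. Kazhdan and Patterson \cite{KP1,KP2} expressed the Whittaker dimension through the character, and the metaplectic correspondence of Flicker and Kazhdan \cite{FK} identifies that character as a lift of the trivial character. The resulting formula makes sense for every $p$. For general groups we know of no earlier formula when $p\mid n$, and this case is listed as a problem in \cite[\S1.4]{LiS}.

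\subsection{Main formula}
Let $\Phi$, $\Delta$ and $W$ be the roots, simple roots and Weyl group of $G$. Let $Q$ be the quadratic form of the cover, and put
$$n_\alpha=\frac{n}{\gcd(n,Q(\alpha^\vee))},\qquad \alpha_H=\frac{\alpha}{n_\alpha},\qquad N=|\msc X|.$$
The $\alpha_H$ form the root system $\Phi_H$ of the principal endoscopic group $H$. Set
$$\msc Z=\Hom(\Z\Phi_H/\Z\Phi,\ \mu_n)\simeq\prod_{\alpha\in\Delta}\mu_{n_\alpha},$$
and write $\alpha_H(\zeta)\in F^\times$ for the value of $\zeta\in\msc Z$ at $\alpha_H$. The non-degenerate characters $\psi$ of the maximal unipotent subgroup fall into finitely many orbits under the torus, and ``mean over $\psi$'' refers to these orbits.

\begin{thm}\label{T:A}
Let $\wt G$ be any $n$-fold Brylinski--Deligne cover of a split connected reductive group over $F$, and let $\Theta(\chi)$ be any theta representation of $\wt G$. The mean over $\psi$ of $\dim\Wh(\Theta(\chi))$ is
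\begin{equation}\label{F:A}
\frac{N\cdot|N|_F^{-1/2}}{|W|\cdot|\msc Z|}\ \sum_{\zeta\in\msc Z}\ \prod_{\alpha>0}|1-\alpha_H(\zeta)|_F .
\end{equation}
If $G$ has connected center, then \eqref{F:A} is the dimension for every $\psi$.
\end{thm}

In particular, $\Theta(\chi)$ is generic for some $\psi$ if and only if $\msc Z$ contains a point at which no $\alpha_H$ equals $1$. This condition does not involve $F$. The dimension does involve $F$, as the following special cases show.

\begin{cor}\label{C:B}
Let $G$ be almost simple and simply-connected, with rank $r$, Coxeter number $h$ and exponents $e_1,\dots,e_r$. Let $Q$ take the value $1$ on short coroots. In each case below there is a unique theta representation $\Theta$, and the formula holds for every $\psi$.
\begin{enumerate}
\item[(i)] If $n=h+1$, then $\dim\Wh(\Theta)=1$, whatever $p$ is.
\item[(ii)] If $n=p>h$, then
$$\dim\Wh(\Theta)=|p|_F^{-\frac{r(p-1-h)}{2(p-1)}}\cdot\prod_{i=1}^r\frac{p-e_i}{e_i+1}.$$
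\end{enumerate}
\end{cor}

\subsection{Main results}
Theorem \ref{T:A} is a consequence of a formula for the whole character. In \S\ref{S:cov} we single out a class of covers which we call \emph{full}. It contains all covers of $G_2$, $F_4$ and $E_8$, and every cover of a simply-connected group is the restriction of a full cover to the derived subgroup.

For a maximal torus $S\subset G$ there is an isogeny $\iota:S_H\to S$, where $S_H$ is a maximal torus of $H$. For a full cover and $x\in S_H(F)$ with $\iota x$ regular, we construct in \S\ref{S:st} a lift $x^*\in\wt G$ of $\iota x$. Let $D_G$ and $D_H$ be the Weyl discriminants.

\begin{thm}\label{T:C}
Let $\wt G$ be a full cover, and let $\Theta=\Theta(\chi_0)$ be the theta representation normalized as in \eqref{F:chi0}. If $\wt\gamma\in\wt G$ lies over a regular element $\gamma\in S(F)$, then the character of $\Theta$ is given by
$$\Tr\,\Theta(\wt\gamma)=|N|_F^{-1/2}\sum_{x\in S_H(F),\ \iota x=\gamma}(\wt\gamma/x^*)\cdot\frac{|D_H(x)|_F^{1/2}}{|D_G(\gamma)|_F^{1/2}},$$
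where $\wt\gamma/x^*\in\mu_n$ is viewed in $\C^\times$.
\end{thm}

Call the right hand side $\Lambda$. In \S\ref{S:norm} we show by Tate duality that $\Lambda$ has elliptic norm one. In \S\ref{S:tf} we show that $\Lambda$ is a locally finite combination of irreducible characters. For this we compare simple trace formulas for $\wt G$ and $H$, with high convolution powers of a positive function at the archimedean places. These powers isolate the trivial representation of $H$. Positivity then allows an arbitrary test function at the given place, so that no transfer theorem for singular orbital integrals is needed when $p\mid n$. The two properties of $\Lambda$ give Theorem \ref{T:C} in \S\ref{S:char}. Theorem \ref{T:A} and Corollary \ref{C:B} follow in \S\ref{S:wh}.

Several ingredients come from earlier work. Comparing trace formulas, and concluding by Casselman's theorem and orthogonality, is the method of \cite{FK}. Stable conjugacy on covers was formulated through the isogeny $\iota$ by W.-W. Li \cite{Li4} for symplectic groups; see \cite{LZ} for a recent version. Our normalization by Steinberg's section imitates Kottwitz's use of Kostant's section \cite{Ko2}. At the unramified places we descend to Ng\^o's standard and non-standard fundamental lemmas, as Li did for the metaplectic group \cite{Li1}. Locating the trivial representation by an average over the space of stable classes is an idea of \cite{FLN}.

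\section{Covering group}\label{S:cov}

\subsection{Notation}
We follow \cite{BD,GG,Ga3}. Fix a Borel subgroup $TU$ of $G$ and pinnings $e_\alpha$. Let $X$ and $Y$ be the character and cocharacter lattices of $T$, and let $Y^{sc}$ be the coroot lattice. The $K_2$-extension $\wt{\mathbf G}$ is incarnated by a pair $(D,\eta)$. We put $Q(y)=D(y,y)$ and $B(y,y')=D(y,y')+D(y',y)$, and we write $B(y)\in X$ for $B(y,-)$.

For a field $E\supset\mu_n$ of characteristic zero over which $\wt{\mathbf G}$ is defined, put
$$\wt G(E)=\wt{\mathbf G}(E)/nK_2(E).$$
The Hilbert symbol identifies $K_2(F)/n$ with $\mu_n$, and $\wt G=\wt G(F)$. We fix an embedding $\mu_n\subset\C^\times$. Representations are genuine, and test functions on $\wt G$ are anti-genuine. From now on $|\cdot|$ denotes the absolute value of the local field under discussion when applied to a scalar.

Unipotent subgroups lift canonically, and we identify them with their lifts. Put $\wt w_\alpha=e_\alpha(1)e_{-\alpha}(-1)e_\alpha(1)$, and let $\wt h_\alpha(a)$ be the usual lift of $\alpha^\vee(a)$. There is a section $\s$ over $T$, with bimultiplicative cocycle, such that
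\begin{equation}\label{F:rel}
\begin{aligned}
\s(y(a))\,\s(y'(a'))&=\{a,a'\}^{D(y,y')}\,\s(y(a)y'(a')),\\
\wt w_\alpha\,\s(y(a))\,\wt w_\alpha^{-1}&=\s(y(a))\,\wt h_\alpha(a^{-\angb y\alpha}).
\end{aligned}
\end{equation}
If $\eta=1$, then $\wt h_\alpha(a)=\s(\alpha^\vee(a))$ for $\alpha\in\Delta$.

The group $H$ is split, with cocharacter lattice
$$Y_H=Y_{Q,n}=\{y\in Y:\ B(y)\in nX\},$$
roots $\alpha_H$ and coroots $\alpha_H^\vee=n_\alpha\alpha^\vee$. Let $T_H$ be its torus, $Y_H^{sc}$ its coroot lattice and $A_H$ its center. The inclusion $Y_H\subset Y$ gives an isogeny $\iota:T_H\to T$, whose kernel $C$ has order $N$. The map $y\otimes a\mapsto(ny)(a)$ identifies $\msc X\otimes\mu_n$ with $C$. For $y\in Y$, the form $B(y)/n$ is a character of $T_H$. Since $B(\alpha^\vee)=Q(\alpha^\vee)\alpha$, we have
\begin{equation}\label{F:m}
B(\alpha^\vee)/n=m_\alpha\alpha_H\quad\text{with}\quad\gcd(m_\alpha,n_\alpha)=1.
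\end{equation}

\subsection{Theta representation}
The center $Z(\wt T)$ is the preimage of $\iota T_H(F)$, see \cite{We}. A genuine character $\chi$ of $Z(\wt T)$ determines an irreducible representation $i(\chi)$ of $\wt T$ and a normalized principal series $I(\chi)$. One has
\begin{equation}\label{F:dim}
\dim\Wh(I(\chi))=\dim i(\chi)=[T(F):\iota T_H(F)]^{1/2}=N|N|^{-1/2}.
\end{equation}
We write $i_P$ and $r_P$ for normalized induction and Jacquet module, and $r_0$ for the Jacquet module along $U$.

Call $\chi$ \emph{exceptional} if $\chi(\wt h_\alpha(a^{n_\alpha}))=|a|^{-1}$ for all $\alpha\in\Delta$. Such a $\chi$ is regular. The irreducible subquotients of $I(\chi)$ therefore have nonzero Jacquet modules $r_0$, which partition the set of $i({}^w\chi)$, $w\in W$. The \emph{theta representation} $\Theta(\chi)$ is the unique irreducible subrepresentation of $I(\chi)$. It is the only irreducible representation whose Jacquet module contains $i(\chi)$. It is also the Langlands quotient for the dominant conjugate of $\chi$, which is the definition in \cite{KP1,Ga1}.

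\subsection{Full covers}
\begin{dfn}
A cover with $\eta=1$ is \emph{full} if
\begin{enumerate}
\item[(F1)] $G_\der$ is simply-connected, and $y\mapsto(\angb y\alpha)_{\alpha\in\Delta}$ maps $Y$ onto $\Z^\Delta$;
\item[(F2)] $y\mapsto(\angb y{\alpha_H})_{\alpha\in\Delta}$ maps $Y_H$ onto $\Z^\Delta$;
\item[(F3)] $D(Y_H,Y)\subset n\Z$.
\end{enumerate}
\end{dfn}
The two surjectivity conditions say that $G$ and $H$ have connected center. A full cover is defined over $\Q$, and its restriction to a standard Levi subgroup is full.

\begin{lm}\label{L:full}
For a full cover the following hold.
\begin{enumerate}
\item[(i)] $H_\der$ is simply-connected. The $W$-coinvariants of $Y$ and of $Y_H$ are torsion-free.
\item[(ii)] The natural map $C\to\msc Z$ is onto. Its kernel $C\cap A_H$ has order $N_0:=[Y/Y^{sc}:Y_H/Y_H^{sc}]$. Moreover, $\iota T_H(E)\cap G_\der(E)=\iota\big((T_H\cap H_\der)(E)\big)$.
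\item[(iii)] The map $\s:\iota T_H(E)\to\wt G(E)$ is a $W$-equivariant homomorphism.
\end{enumerate}
\end{lm}
\begin{proof}
Let $y=\sum_{\alpha\in\Delta}k_\alpha\alpha^\vee\in Y_H$. Pairing $y$ with the elements of $Y$ dual to $\Delta$ gives $n\mid k_\alpha Q(\alpha^\vee)$. Thus $Y_H\cap Y^{sc}=Y_H^{sc}$, and $Y_H/Y_H^{sc}$ is torsion-free. By (F1) and (F2) the coinvariants are $Y/Y^{sc}$ and $Y_H/Y_H^{sc}$. This proves (i).

We have $\alpha_H((ny)(a))=a^{n\angb y\alpha/n_\alpha}$, so $C\to\msc Z$ is onto by (F1). Its kernel has order $N/\prod_{\alpha\in\Delta}n_\alpha=N_0$. The group $C$ consists of rational points and surjects onto the kernel of $H/H_\der\to G/G_\der$. This gives the last claim in (ii). Finally, (iii) follows from \eqref{F:rel} and (F3).
\end{proof}

For a full cover we may thus define an exceptional character by
\begin{equation}\label{F:chi0}
\chi_0(\s(\iota x))=\delta_H(x)^{-1/2},\qquad x\in T_H(F),
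\end{equation}
where $\delta_H$ is the modular character of the Borel subgroup of $H$. We also put $Z_1=\s(\iota A_H(F))$, a central subgroup of $\wt G$.

\begin{lm}\label{L:plus}
Every cover of a semisimple simply-connected $G$ is the restriction of a full cover of a group $G_+$ with derived subgroup $G$.
\end{lm}
\begin{proof}
The cover is determined by $Q$. Order $\Delta$, and let $D_0(\alpha^\vee,\beta^\vee)$ be $B(\alpha^\vee,\beta^\vee)$, $Q(\alpha^\vee)$ or $0$ according as $\alpha<\beta$, $\alpha=\beta$ or $\alpha>\beta$. Then $D_0(Y_H^{sc},Y)\subset n\Z$. Let $P^\vee$ be the coweight lattice. Take
$$Y_+=\{(\omega+y,\omega):\ \omega\in P^\vee,\ y\in Y\},$$
with roots and coroots coming from the first factor, and
$$D_+\big((\omega+y,\omega),(\omega'+y',\omega')\big)=B(\omega,y')+D_0(y,y').$$
The associated quadratic form $Q(\omega+y)-Q(\omega)$ is $W$-invariant and extends $Q$. An element $(\omega+y,\omega)$ lies in $(Y_+)_H$ if and only if $y\in Y_H^{sc}$ and $n_\alpha\mid\angb\omega\alpha$ for all $\alpha\in\Delta$. Conditions (F1)--(F3) follow.
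\end{proof}

\subsection{Harmonic analysis}\label{SS:HA}
Let the cover be full. For genuine class functions invariant under $Z_1$, define
$$\angb{\phi}{\phi'}=\sum_S\frac1{|W(G(F),S)|}\int_{S(F)/Z_1}|D_G|\,\phi\,\overline{\phi'}.$$
Here $S$ runs over the conjugacy classes of elliptic maximal tori, and $S(F)/Z_1$ has volume one. We use the following known results.
\begin{enumerate}
\item[(A)] Characters are locally integrable and have local character expansions \cite[\S4]{Li2}. With suitable measures, the coefficient of the regular nilpotent orbit is $\dim\Wh(\pi)$, for every $p$ \cite{Pat}.
\item[(B)] Let $P$ be a parabolic subgroup with Levi factor $M$. Let $\wt M^-$ be the set of elements of $\wt M$ whose eigenvalues on the nilradical of $P$ all have absolute value less than $1$. On the regular elements of $\wt M^-$ one has $|D_G|^{1/2}\Tr\,\pi=|D_M|^{1/2}\Tr\,r_P(\pi)$. This is Casselman's theorem \cite{Cas}. Its proof uses only Iwahori factorizations of small congruence subgroups, and so applies to covers, as in \cite{FK}.
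\item[(C)] Consider a linear form on the Grothendieck group of representations trivial on $Z_1$. Suppose it vanishes on properly induced representations and outside one cuspidal support. Then it is $\pi\mapsto\Tr\,\pi(\varphi)$ for some $\varphi\in C_c^\infty(\wt G/Z_1)$ whose non-elliptic regular orbital integrals vanish. This is the trace Paley--Wiener theorem \cite{BDK}, \cite[\S3]{Li3}, together with the density theorem \cite[\S5.8]{Li2}.
\item[(D)] If $\pi$ is square-integrable and trivial on $Z_1$, then $\angb{\Tr\,\pi}{\Tr\,\pi}=1$. A pseudo-coefficient of $\pi$ is a function as in (C), and its elliptic orbital integrals are $\overline{\Tr\,\pi}$. This follows from the local trace formula \cite[\S5]{Li2}, as in \cite[\S\S5--6]{Ar2}.
\item[(E)] A nonzero virtual representation whose proper Jacquet modules all vanish is not a linear combination of properly induced representations. This is a formal consequence of the geometric lemma \cite[\S5]{BDK}.
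\end{enumerate}

\section{Stable conjugacy}\label{S:st}
From here to the end of \S\ref{S:char}, the cover is full.

Let $S\subset G$ be a maximal torus over $E$. The Galois group acts on its cocharacter lattice through $W$, so we obtain a twisted form $\iota:S_H\to S$ with kernel $C_S$. A \emph{pair} $(\gamma,x)$ consists of a regular semisimple $\gamma\in G(E)$, with centralizer $S$, and a point $x\in S_H(E)$ with $\iota x=\gamma$. Put
$$\fc=\iota^{-1}(T_{\rm reg})/W.$$
The derived subgroups of $G$ and $H$ are simply-connected. Hence, by \cite{St}, the set $\fc(E)$ parametrizes both the stable classes of pairs and the stable classes in $H(E)$ which are regular for $G$.

\subsection{Transport of lifts}
Let $\wt S_H(E)$ be the pull-back of $\wt S(E)$ along $\iota$. Its elements are written $(x,\wt\gamma)$.

\begin{lm}\label{L:cg}
Let $g\in G(\wt E)$ be such that $\Int(g):S\to S'$ is defined over $E$. There is an isomorphism of central extensions
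$$c_g:\wt S_H(E)\longrightarrow\wt{S}{}'_H(E)$$
lifting $\Int(g)$. It depends only on $\Int(g)|_S$, is compatible with composition and with extension of $E$, and is conjugation by $g$ if $g\in G(E)$. It fixes $(a,\s(\iota a))$ for $a\in A_H(E)$.
\end{lm}
\begin{proof}
By \cite[Theorem 3.16]{BD}, a $K_2$-extension of a torus amounts to a quadratic form together with a Galois-equivariant central extension of the cocharacter lattice by $\wt E^\times$. This equivalence respects pull-back, Baer sum and base change. By the commutator formula coming from \eqref{F:rel}, conjugation by $t\in S(\wt E)$ corresponds to the automorphism given by $y\mapsto B(y)(t)^{\pm1}$, with a fixed sign. On the cocharacter lattice of $S_H$ this is $b(t)^n$, where
$$b(t)(y)=(B(y)/n)(t)^{\pm1}.$$

Put $t_\tau=g^{-1}\tau(g)\in S(\wt E)$ for $\tau$ in the Galois group. Let $\mathbf D$ be the twist of the trivial $K_2$-extension of $S_H$ by the cocycle $b(t_\tau)$. Then $\Int(g)$ defines an isomorphism over $E$:
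$$\iota^*\wt{\mathbf S}+n\mathbf D\ \simeq\ \iota^*\wt{\mathbf S}{}'.$$
Given $(x,\wt\gamma)$, choose a lift $d\in\mathbf D(E)$ of $x$, and let $c_g(x,\wt\gamma)$ be the image of $((x,\wt\gamma),d,\dots,d)$. Changing $d$ changes the result by an element of $nK_2(E)$, so $c_g$ is a well-defined homomorphism.

If $g$ is replaced by $gt$, then $b(t)$ identifies the two extensions $\mathbf D$ compatibly with the displayed isomorphisms. Under composition the cocycles multiply, and for $g\in G(E)$ the cocycle is trivial. For the last claim take $g\in G_\der(\wt E)$. Then $g$ centralizes the extension over the center, and $b(t_\tau)$ is trivial on the cocharacters of $A_H$.
\end{proof}

\subsection{The tame case}\label{SS:tame}
In this subsection $E$ is a $p$-adic field with $p\nmid n$ and residue field $\mathbf F_q$. Let $E^{un}$ be its maximal unramified extension, with Frobenius $\sigma$. Push out $\wt{\mathbf G}(E^{un})$ by the tame symbol $\partial$ to obtain an extension $\hat G$ of $G(E^{un})$ by $\wt{\mathbf F}_q^\times$. Then $\wt G(E)$ is the push-out of $\hat G^\sigma$ by $a\mapsto a^{(q-1)/n}$. We identify roots of unity of order prime to $p$ with their reductions.

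Since $H^1(E^{un},S)=1$, we may take $g\in G(E^{un})$ in Lemma \ref{L:cg}. Put $t=g^{-1}\sigma(g)$. Let $\nu$ be a cocharacter of $S$ which represents the Kottwitz invariant of $t$ in the inertia coinvariants. It also represents the class of $g$ under the Tate--Nakayama isomorphism between $H^1(E,S)$ and the torsion in the Galois coinvariants. For bounded $x\in S_H(E)$, let $\kappa_x(\nu)$ be the reduction of the unit $(B(\nu)/n)(x)$.

\begin{lm}\label{L:tame}
Let $x\in S_H(E)$ be bounded, and let $\hat\gamma\in\hat G^\sigma$ lift $\iota x$. Then $g\hat\gamma g^{-1}$ is fixed by $\sigma$ if and only if $\kappa_x(\nu)^n=1$. In that case
$$c_g(x,\hat\gamma)=\kappa_x(\nu)^{e}\cdot(\Int(g)x,\ g\hat\gamma g^{-1})\quad\text{in }\wt{S}{}'_H(E),$$
where the sign $e=\pm1$ depends only on conventions.
\end{lm}
\begin{proof}
Over $E^{un}$, the element $b(t)$ is an automorphism of the trivial extension of $S_H$. It therefore gives a homomorphism $x\mapsto\{t,x\}\in K_2(E^{un})$. We claim that, with a fixed sign,
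\begin{equation}\label{F:pair}
\partial\{t,x\}=\kappa_x(\nu)^{\pm1}.
\end{equation}
Let $E'/E^{un}$ be a finite Galois extension splitting $S$, of degree $l$. The norm $S(E')\to S(E^{un})$ is onto. By functoriality it is thus enough to treat the corresponding pairing on ${\rm Res}_{E'/E^{un}}\mathbf G_m$, with $t\in E'^\times$ and $x$ a unit of $E'$.

Over $E'$ this pairing becomes $\prod_\tau\{\tau t,\tau x\}^{\pm1}$, and passing to $E'$ raises the tame symbol to the $l$-th power. So the two sides of \eqref{F:pair} have the same $l$-th power. Their ratio is then a homomorphism from the units of $E'$ to a finite group of order prime to $p$. It is trivial because these units are divisible by every integer prime to $p$. This proves \eqref{F:pair}.

Now $\sigma(g\hat\gamma g^{-1})=[t,\iota x]\cdot g\hat\gamma g^{-1}$ and $[t,\iota x]=\partial\{t,x\}^{\pm n}$, which gives the first assertion. The extension $\mathbf D$ is trivial over $E^{un}$, with Frobenius twisted by $\{t,-\}$. A rational lift $d$ of $x$ thus has a tame coordinate $\beta\in\wt{\mathbf F}_q^\times$ with $\beta^{q-1}=\kappa_x(\nu)^e$. By construction, $c_g$ sends $\hat\gamma$ to $\beta^n\cdot g\hat\gamma g^{-1}$. The image of $\beta^n$ in $\mu_n$ is $\beta^{q-1}$.
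\end{proof}

\subsection{The lift $x^*$}
Order $\Delta$. Put $\wt w=\prod_{\alpha\in\Delta}\wt w_\alpha$, with image $w=\prod w_\alpha$ in $G$, and
$$\wt\Sigma(E)=U(E)\cdot\wt w\cdot\s(\iota T_H(E))\cdot U(E)\subset\wt G(E).$$
This set maps bijectively onto its image $\Sigma(E)\subset G(E)$.

For $t\in T$ let $\Sigma_t=(\prod_{\alpha\in\Delta}U_\alpha w_\alpha)\,t$. By \cite[Theorem 1.4]{St}, $\Sigma_t$ consists of regular elements and maps isomorphically onto the variety of semisimple classes in $tG_\der$. By \cite[8.9]{St} and \cite{HL}, conjugation is an isomorphism $U\times\Sigma_t\to UwtU$. These results are stated for $t=1$. One reduces to that case over $\wt E$ by a central translation and a conjugation by $T$.

\begin{lm}\label{L:St}
Let $(\gamma,x)$ be a pair over $E$. There is $\wt\gamma_0\in\wt\Sigma(E)$ whose image $\gamma_0$ is stably conjugate to $\gamma$, and $\wt\gamma_0$ is unique up to $G(E)$-conjugacy.
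\end{lm}
\begin{proof}
The map $T_H(E)\to(H/H_\der)(E)$ is onto. So there is $t\in\iota T_H(E)$ with $\gamma\in tG_\der$, and we take $\gamma_0\in\Sigma_t(E)$.

By Lemma \ref{L:full}(ii), two choices of $t$ differ by an element of $\iota((T_H\cap H_\der)(E))$. As $w$ is a Coxeter element, (F2) gives $(w^{-1}-1)Y_H=Y_H^{sc}$. By Lemma \ref{L:full}(iii) we can therefore make the two choices of $t$ equal through a conjugation by $\iota T_H(E)$, which preserves $\wt\Sigma(E)$. Conjugating by $U(E)$, we move both elements into $\Sigma_t$, where they coincide.
\end{proof}

\begin{dfn}
With $\gamma_0$ as above, choose $g$ with $g\gamma_0g^{-1}=\gamma$, and put $x_0=\Int(g)^{-1}x$. Define the lift $x^*\in\wt G(E)$ of $\gamma$ by
$$c_g(x_0,\wt\gamma_0)=(x,x^*).$$
\end{dfn}

By Lemmas \ref{L:cg} and \ref{L:St}, the lift $x^*$ is well defined and is compatible with $G(E)$-conjugation and with field extension. In particular $x^*$ is central in $\wt S(E)$. One also has $(xa)^*=x^*\s(\iota a)$ for $a\in A_H(E)$.

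Over a local field, $x^*$ is continuous in $x$. Indeed, $\gamma_0$ can be chosen continuously, nearby regular elements in one stable class are conjugate by an element near $1$, and $c_g$ is continuous because it respects $n$-th powers.

\begin{lm}\label{L:Levi}
If $\gamma$ lies in a standard Levi subgroup $M$, then the lifts $x^*$ defined in $\wt M$ and in $\wt G$ agree. In particular $x^*=\s(\iota x)$ for $x\in T_H(E)$.
\end{lm}
\begin{proof}
We may assume that $x^*$, computed in $\wt M$, is $\wt\gamma=\prod_{\alpha\in\Delta_M}e_\alpha(a_\alpha)\wt w_\alpha\cdot\s(t)$. For each $\beta\in\Delta-\Delta_M$ insert, at the position of $\beta$, the factor
$$e_{-\beta}(-1)=e_\beta(-1)\,\wt w_\beta\,e_\beta(-1).$$
The new element lies in $\wt\Sigma(E)$, since $\prod w_\alpha$ is a reduced word. It also has the form $u\wt\gamma$, with $u$ in the unipotent radical of the opposite parabolic subgroup. As $\gamma$ is regular in $G$, the element $u\wt\gamma$ is conjugate to $\wt\gamma$ under that radical.
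\end{proof}

\subsection{The function $\Lambda$}
Over a $p$-adic field $E$, let $\Lambda=\Lambda_G$ be the right hand side in Theorem \ref{T:C}. It is a genuine class function, invariant under $Z_1$ and locally constant on the regular set. It is locally integrable because $|D_G|^{1/2}\Lambda$ is locally bounded.

Give the maximal compact subgroup of $S_H(E)$ volume one, and transport this measure to $S(E)$ by the local isomorphism $\iota$. For test functions $f$ on $\wt G(E)$ and $h$ on $H(E)$, and for $x\in\fc(E)$, put
\begin{align*}
\SO(x,f)&=|D_G(\iota x)|^{1/2}\sum_{(\gamma',x')}\int_{G(E)/S'(E)}f(g\,x'^*g^{-1})\,dg,\\
\SO(x,h)&=|D_H(x)|^{1/2}\sum_{x'}\int_{H(E)/S'_H(E)}h(gx'g^{-1})\,dg.
\end{align*}
The sums run over the rational classes in the stable class $x$. The same definitions apply over $\C$, with any fixed measure on $T_H(\C)$. Let $dx$ be the measure on $\fc(E)$ induced from the tori $S_H(E)$. For a character $\xi$ of $H(E)/H_\der(E)$, Weyl's integration formula gives
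\begin{equation}\label{F:Weyl}
\begin{aligned}
\Lambda(f)&=|N|^{-1/2}\int\SO(x,f)\,|D_H(x)|^{1/2}dx,\\
\xi(h)&=\int\SO(x,h)\,\xi(x)\,|D_H(x)|^{1/2}dx.
\end{aligned}
\end{equation}

\section{The elliptic norm of $\Lambda$}\label{S:norm}
Fix a totally imaginary number field $k\supset\mu_n$ and a place $v$ with $k_v=F$. By the theorems of Kneser, Harder and Chernousov, $H^1(-,G)$ and $H^1(-,H)$ vanish over $k$ and over its completions. So the rational classes in a stable class of pairs are parametrized by $H^1(-,S)$.

\begin{lm}\label{L:kappa}
Let $(\gamma,x)$ be a pair over $F$ with $S$ elliptic, and let $\zeta\in C_S(F)$. The mean of $(x'\zeta)^*/x'^*$ over the rational classes $(\gamma',x')$ in the stable class is $1$ if $\zeta\in A_H$, and is $0$ otherwise.
\end{lm}
\begin{proof}
The central case is clear. Let $\zeta$ be non-central, and define $\lambda(g)\in\mu_n$ by $c_g(\zeta,1)=(\Int(g)\zeta,\lambda(g))$. Since $c_g$ is a homomorphism, the ratio in question is a constant multiple of $\lambda(g)$. We must show that $\lambda$ has mean zero on $H^1(F,S)$. Replacing $S$ by a stable conjugate changes $\lambda$ only by a translation and a constant factor.

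View $\zeta$ in $T_H$. Its stabilizer $W_\zeta$ is a reflection group, as $H_\der$ is simply-connected. It contains the Galois image of the elliptic torus $S$, so its Coxeter elements are elliptic in $W$. Choose a finite place $u\ne v$ not dividing $n$. Apply weak approximation to the affine space ${\rm Lie}(T_H)/W_\zeta$. This gives a homomorphism ${\rm Gal}(\wt k/k)\to W_\zeta$ which agrees with the given one at $v$, and is unramified of Coxeter type at $u$. Let $\Gamma\supset\Gamma_v,\Gamma_u$ be the images. A regular rational point of the corresponding twist of $T_H$ gives a pair over $k$. We may thus assume that $S$ and $\zeta$ are defined over $k$.

By Tate--Nakayama duality the sequence
\begin{equation}\label{F:TN}
H^1(k,S)\longrightarrow\bigoplus_{u'}H^1(k_{u'},S)\longrightarrow(Y_\Gamma)_\tors
\end{equation}
is exact. Since $S$ is elliptic at $u$, the group $H^1(k_u,S)=(Y_{\Gamma_u})_\tors$ surjects onto $(Y_\Gamma)_\tors$. Hence any $\nu_v\in H^1(F,S)$ comes from a global class which is trivial outside $\{u,v\}$ and satisfies $\nu_u=-\nu_v$ in $Y_\Gamma$. Represent this class by $g\in G(\wt k)$.

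Then $\lambda(g)\in K_2(k)/n$, and its local images outside $\{u,v\}$ are trivial. Hilbert reciprocity and Lemma \ref{L:tame}, applied at $u$ with $\hat\gamma=1$, give
$$\lambda(\nu_v)=\lambda(\nu_u)^{-1}=(B(\nu_v)/n)(\zeta)^{e}.$$
This is a character of $H^1(F,S)=(Y_{\Gamma_v})_\tors$. By ellipticity this group contains the classes of all coroots. Some $\alpha_H(\zeta)\in\mu_{n_\alpha}$ differs from $1$, so the character is non-trivial by \eqref{F:m}.
\end{proof}

\begin{prop}\label{P:norm}
One has $\angb\Lambda\Lambda=1$.
\end{prop}
\begin{proof}
Let $S$ be elliptic, and write $h^i(-)$ for the order of $H^i(F,-)$. Expanding the square and using Lemmas \ref{L:kappa} and \ref{L:full}(ii), we get
\begin{equation}\label{F:sq}
\sum_{\gamma'}|D_G(\gamma')|\cdot(\Lambda\overline\Lambda)(\gamma')=|N|^{-1}N_0\,h^1(S)\sum_{\iota x=\gamma}|D_H(x)|,
\end{equation}
where $\gamma'$ runs over the rational classes in the stable class of $\gamma$. Let $R=S(F)/\iota S_H(F)$. There is an exact sequence
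$$1\to R\to H^1(C_S)\to H^1(S_H)\to H^1(S)\to H^2(C_S)\to H^2(S_H)\to H^2(S).$$
By local duality and ellipticity, the kernel of the last map is dual to the cokernel of $X(G/G_\der)\to X(H/H_\der)$. It therefore has order $N_0$. Tate's formula $h^0(C_S)h^2(C_S)/h^1(C_S)=|N|$ now yields
$$\frac{h^0(C_S)}{\#R}=\frac{|N|\cdot h^1(S_H)}{N_0\cdot h^1(S)}.$$
The mean of $\sum_{\iota x=\gamma}|D_H(x)|$ over $S(F)/Z_1$ is $h^0(C_S)/\#R$ times the mean of $|D_H|$ over $S_H(F)/A_H(F)$. So the mean of \eqref{F:sq} is $h^1(S_H)$ times the mean of $|D_H|$.

Stable classes of elliptic tori in $G$ and in $H$ correspond bijectively and have the same stable Weyl groups. Hence $\angb\Lambda\Lambda$ is the elliptic pairing of the trivial character of $H(F)$ with itself. This is $1$, since on the elliptic set the trivial character is, up to sign, the Steinberg character.
\end{proof}

\section{Comparison of trace formulas}\label{S:tf}

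\subsection{The unit element}
For almost all finite places $u$ of $k$, an integral model of $\wt{\mathbf G}$ gives a lift of $K=G(O_u)$ to $\hat G^\sigma$. This lift contains $e_\alpha(O_u)$ and $\s(T(O_u))$. Let $f_u^0$ be the anti-genuine function supported on $\mu_nK$ and equal to $1$ on $K$. Let $h_u^0$ be the characteristic function of $K_H=H(O_u)$. Both $K$ and $K_H$ have volume one.

We use two theorems of Ng\^o \cite[Th\'eor\`emes 1 and 2]{Ngo}, transferred to $p$-adic fields in \cite{Wa,CHL}. They concern orbital integrals of the characteristic function of the standard lattice in a Lie algebra, normalized by the square root of the discriminant. They hold when $p$ is large relative to the root data.
\begin{enumerate}
\item[(N1)] Let $L$ be unramified and let $\kappa$ define an unramified endoscopic group $L_\kappa$. The $\kappa$-orbital integral for $L$, with base point on Kostant's section, equals the stable orbital integral for $L_\kappa$.
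\item[(N2)] The stable orbital integrals agree for two unramified groups with isogenous root data.
\end{enumerate}

\begin{lm}\label{L:FL}
For almost all $u$, one has $\SO(x,f_u^0)=\SO(x,h_u^0)$ for all $x\in\fc(k_u)$.
\end{lm}
\begin{proof}
Put $E=k_u$. We exclude finitely many $u$, so that Steinberg's section is defined over $O_u$ and has regular reduction, the logarithm is defined on topologically unipotent elements, and (N1) and (N2) hold for all root systems of rank at most that of $G$.

Both sides vanish unless $x$ is bounded. In that case we may take the pair $(\gamma,x)$ with $\gamma\in\Sigma_t(O_u)$ and $t\in\iota T_H(O_u)$. Then $\gamma$ has regular reduction and $x^*\in K$. We may also embed $S_H$ in $H$ so that $x\in K_H$. Let $x=s\cdot x_1$ and $\gamma=\delta\cdot\gamma_1$ be the topological Jordan decompositions, with $\delta=\iota s$ of order prime to $p$. Put $L=G_\delta$.

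By \cite[Proposition 7.1]{Ko1}, the groups $L$ and $H_s$ are unramified, and their intersections with $K$ and $K_H$ are hyperspecial. Moreover, a stable conjugate of $\delta$ lying in $K$ is $K$-conjugate to $\delta$, and likewise for $s$. Therefore $\SO(x,h_u^0)$ is the normalized stable orbital integral of the unit element of $H_s$ at $x_1$, and
$$\SO(x,f_u^0)=|D_L(\gamma_1)|^{1/2}\int_{(L/S)(E)}f_u^0\big((\Int(g)x)^*\big)\,dg.$$

Let $L_{sc}$ be the simply-connected cover of $L_\der$, and let $S_{sc}$ be the preimage of $S$. Represent $g$ in $L_{sc}(E^{un})$, and let $\nu$ be as in \S\ref{SS:tame}. Then $\nu$ lies in the coroot lattice of $L$. Write the lift of $\gamma$ in $K$ as $\hat\delta\hat\gamma_1$.

The group $L_{sc}(E^{un})$ is perfect, so $g$ commutes with $\hat\delta$. By Lemma \ref{L:tame}, conjugation by $g$ takes $\sigma$-fixed lifts of topologically unipotent elements of $S(E)$ to $\sigma$-fixed elements. A pro-$p$ group has only one splitting, so $g\hat\gamma_1g^{-1}$ is the topologically unipotent lift of $g\gamma_1g^{-1}$. Lemma \ref{L:tame} now gives
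$$f_u^0\big((\Int(g)x)^*\big)=\kappa(\nu)\cdot 1_K(g\gamma_1g^{-1}),\qquad\kappa(\nu)=(B(\nu)/n)(s)^{-e}.$$

A root $\alpha$ belongs to $L$ if and only if $\alpha_H(s)\in\mu_{n_\alpha}$. For such $\alpha$, we have $\kappa(\alpha^\vee)=\alpha_H(s)^{-em_\alpha}\in\mu_n$ by \eqref{F:m}. Thus $\kappa$ is a Galois-invariant element of the torus dual to $S_{sc}$, and
\begin{equation}\label{F:roots}
\kappa(\alpha^\vee)=1\iff\alpha_H(s)=1.
\end{equation}
So $\SO(x,f_u^0)$ is a normalized $\kappa$-orbital integral on the Lie algebra of $L_{sc}$, at the derived component of $\log\gamma_1$. This base point has regular reduction. It is therefore conjugate under $L_{ad}(O_u)$ to a point of Kostant's section.

The inertia group acts on $S_H$ through the Weyl group of $H_s$. By \eqref{F:roots} this is the Weyl group of $L_\kappa$, so $L_\kappa$ is unramified. Again by \eqref{F:roots}, the roots of $H_s$ are the $\alpha/n_\alpha$ with $\alpha$ a root of $L_\kappa$. Thus $\iota$ gives an isogeny between the root data of their derived groups, and it takes $\log x_1$ to $\log\gamma_1$. Central tori do not affect these integrals on the Lie algebra. The lemma follows from (N1) and (N2).
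\end{proof}

\subsection{Test functions}\label{SS:test}
We choose $f_u$ and $h_u$ at every $u\ne v$, always with $\SO(-,f_u)=\SO(-,h_u)$. If $f_u$ has regular support, then $\SO(-,f_u)\in C_c^\infty(\fc(k_u))$. A matching $h_u$ then exists, with support lying over the support of this function.

\emph{First set of places.} Let $V_0$ be a finite set of finite places containing $v$ and the exceptions to Lemma \ref{L:FL}. Let $V_1$ be a disjoint finite set of finite places. Attach a conjugacy class of $W$ to each $u\in V_1$, so that every class occurs and the Coxeter class occurs twice.

For $u\in V_0\cup V_1$ with $u\ne v$, choose a pair $(\gamma_u,x_u)$ with $\gamma_u\in\Sigma(k_u)$. For $u\in V_1$ we require its torus $S$ to be unramified of the attached type. Let $f_u$ be supported on the $\mu_n$-translates of a small neighborhood of $x_u^*$, and equal to $1$ on that neighborhood. We take it so small that every element of the support has a regular image conjugate into $\iota S_H(k_u)$. All terms of $\Lambda(x_u^*)$ are positive, so we may assume $\Lambda(f_u)\ne0$. By \eqref{F:Weyl}, $\int h_u\ne0$.

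\emph{Second set of places.} Let $\Xi$ be the group of automorphic characters of $H/H_\der$ which are trivial at infinity and on $A_H(O_v)$. Only finitely many $\xi\in\Xi$ are unramified outside $V_0\cup V_1$ and satisfy $\xi_u(h_u)\ne0$ for all the $h_u$ chosen so far. For each non-trivial such $\xi$, choose a new finite place $u$ with $\xi_u\ne1$.

Take strictly dominant $a_1,a_2\in T_H(k_u)$ with $\xi_u(a_1)\ne\xi_u(a_2)$. The cosets $a_iT_H(O_u)$ are stable under $C$, have regular image in $T$, and $|D_H|$ is constant on each. By Lemma \ref{L:Levi}, any linear combination of their characteristic functions is $\SO(-,f_u)$ for some $f_u$ with regular support. Choose the combination so that $\xi_u(h_u)=0$ and $\int h_u\ne0$. Every ramified character also vanishes on $h_u$.

At the remaining finite places we take $f_u^0$ and $h_u^0$. The outcome is that, for $\xi\in\Xi$,
\begin{equation}\label{F:kill}
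\prod_{u\ne v,\ u\nmid\infty}\xi_u(h_u)\ne0\iff\xi=1.
\end{equation}

\emph{Archimedean places.} These are complex, so the cover is trivial there. As usual we work modulo the connected real split center. Let $h_\infty\ge0$ be a compactly supported smooth spherical function on $H(k_\infty)$, positive near $1$ and of integral $1$.

Normalized orbital integrals of spherical functions on complex groups are Abel transforms. The Abel transform is an algebra isomorphism onto the $W$-invariant test functions on the real Cartan subspace, and $\iota$ identifies these subspaces for $G$ and $H$. So, for a suitable Haar measure, there is a spherical $f_\infty$ such that the convolution power $f_\infty^{*j}$ matches $h_\infty^{*j}$ for all $j\ge1$.

Given $f_v$ and $h_v$, we write $f^{(j)}$ and $h^{(j)}$ for the global functions with these $j$-th powers at infinity.

\subsection{The geometric sides}
Our functions are supported on regular elliptic elements at two places. The simple trace formula \cite[\S7]{Ar1}, \cite[\S6]{Li3} therefore reads
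\begin{equation}\label{F:TF}
I(f):=\sum_\gamma{\rm vol}\big(S(k)\backslash S(\mathbf A)^1\big)\int_{G(\mathbf A)/S(\mathbf A)}f(g\gamma g^{-1})\,dg=\sum_\Pi a_{\rm disc}(\Pi)\,\Tr\,\Pi(f),
\end{equation}
and similarly for $H$. Here $\gamma$ runs over the regular elliptic classes of $G(k)$, lifted by the rational splitting. The $\Pi$ are the unitary representations in the discrete part of the trace formula. The hypothesis made in \cite{Li3} concerns only real places, and $k$ has none.

\begin{lm}\label{L:geom}
There are positive numbers $m(x)$, $x\in\fc(k)$, and $c_1>0$ with the following property. If we put
$$J_j(\Psi)=\sum_{x\in\fc(k)}m(x)\,\Psi(x)\prod_{u\ne v}\SO(x,h^{(j)}_u)$$
for a function $\Psi$ on $\fc(F)$, then for all $f_v$, $h_v$ and $j$,
$$I(f^{(j)})=c_1J_j(\SO(-,f_v)),\qquad I(h^{(j)})=J_j(\SO(-,h_v)).$$
The second identity remains true if each $h_u$ is replaced by its absolute value on both sides.
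\end{lm}
\begin{proof}
Let $\gamma$ contribute to $I(f^{(j)})$, and let $k'$ be the splitting field of its centralizer $S$. The subgroup ${\rm Gal}(k'/k)$ of $W$ meets every conjugacy class, so it equals $W$.

We first show that $\gamma\in\iota S_H(k)$. Let $o\in H^1(k,C_S)$ be the obstruction. The local orbital integrals are nonzero, so the lifts of $\gamma$ are central in $\wt S(k_u)$ for all $u$. If $u$ splits completely in $k'$, this means that $\gamma\in\iota S_H(k_u)$. The restriction of $o$ to $k'$ is a homomorphism which is thus locally trivial at a set of places of density one. By Chebotarev's theorem it is trivial, and $o$ comes from $H^1(W,C)$.

At the places of $V_1$ we have $\gamma\in\iota S_H(k_u)$. So $o$ is trivial on the subgroup generated by each simple reflection $w_\alpha$. A cocycle representing $o$ then satisfies
$$o(w_\alpha)=w_\alpha(\zeta_\alpha)\zeta_\alpha^{-1}=\alpha_H^\vee(\alpha_H(\zeta_\alpha))^{-1}$$
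for some $\zeta_\alpha\in C$. By Lemma \ref{L:full}(ii) there is a single $\zeta\in C$ with $\alpha_H(\zeta)=\alpha_H(\zeta_\alpha)$ for all $\alpha\in\Delta$. Hence $o$ is the coboundary of $\zeta$.

Thus $\gamma=\iota x$ with $x\in S_H(k)$. There are $N_0$ choices of $x$, since $C^W=C\cap A_H$. The local lifts $x^*$ come from one element of $\wt G(k)$. By Hilbert reciprocity their product is the rational lift of $\gamma$. So $N_0\cdot I(f^{(j)})$ is a sum over rational classes of pairs, of volumes times products of local orbital integrals at $x^*$.

By Lemma \ref{L:full}(i) the last group in \eqref{F:TN} vanishes. Each adelic class in the stable class $x$ therefore comes from exactly $\#\ker^1(k,S)$ rational classes, where $\ker^1$ denotes the locally trivial classes. By the product formula for $D_G(\gamma)$, the stable class contributes
$$\#\ker^1(k,S)\cdot{\rm vol}\big(S(k)\backslash S(\mathbf A)^1\big)\cdot\prod_u\SO(x,f^{(j)}_u).$$
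The same count applies to $H$, and it uses only the supports of the $h_u$. It gives the second identity with
$$m(x)=\#\ker^1(k,S_H)\cdot{\rm vol}\big(S_H(k)\backslash S_H(\mathbf A)^1\big).$$

By Ono's formula and Lemma \ref{L:full}(i), the Tamagawa number times $\#\ker^1$ is $1$ for both $S$ and $S_H$. Our local measures correspond under $\iota$. So do the Tamagawa measures, up to the index of the lattices of rational characters, which is independent of $x$. The two coefficients thus have a constant ratio.
\end{proof}

\subsection{The spectral sides}
Fix a level at the finite places, and consider the $\Pi$ in \eqref{F:TF} which have this level and are spherical at infinity. Genuine automorphic forms of this level on a Levi subgroup $\wt M$ are functions on finitely many quotients of $M(k_\infty)$ by arithmetic subgroups, which need not be congruence subgroups. The counting function of the discrete spectrum has polynomial growth for every arithmetic subgroup \cite{Mu,Ji}. The intertwining operators in the discrete part are unitary.

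Hence the right side of \eqref{F:TF} converges absolutely. Moreover, put $z(\Pi)=\Tr\,\Pi_\infty(f_\infty)$. Then for each $\epsilon>0$ only finitely many of these $\Pi$ have $|z(\Pi)|>\epsilon$. The same statements hold for $H$.

\begin{prop}\label{P:exp}
As distributions on $\wt G$, one has
$$\Lambda=\sum_\pi a(\pi)\,\Tr\,\pi,$$
where $\pi$ runs over the irreducible genuine representations trivial on $Z_1$. For each compact open subgroup, only finitely many $\pi$ with $a(\pi)\ne0$ have a nonzero fixed vector.
\end{prop}
\begin{proof}
We begin with $H$. For unitary $\Pi$, the trace of $h_\infty$ on $\Pi_\infty$ has absolute value less than $1$, unless $\Pi_\infty$ is trivial. If $\Pi_\infty$ is trivial, then $\Pi$ does not occur in a representation unitarily induced from a proper parabolic subgroup. By strong approximation it is then an automorphic character, and $a_{\rm disc}(\Pi)=1$.

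Let $h_v$ be invariant under $A_H(O_v)$. Dominated convergence and \eqref{F:kill} give
\begin{equation}\label{F:lim}
\lim_{j\to\infty}I(h^{(j)})=c_2\int h_v,\qquad c_2\ne0.
\end{equation}
If all the $h_u$ are replaced by their absolute values, then the limit is at most $c_3\int|h_v|$. Here $c_3$ is independent of $h_v$, because only a fixed finite subset of $\Xi$ can contribute.

Now let $f_v$ be any test function invariant under $\s(\iota A_H(O_v))$, and put $\Psi=\SO(-,f_v)$. This function is locally constant on $\fc(F)$ and invariant under $A_H(O_v)$. It vanishes outside a compact open $A_H(O_v)$-stable subset $\Omega_0$ of $(T_H/W)(F)$. It is bounded, by Harish-Chandra's bound for the normalized orbital integrals of the function $|f_v|$ on $G(F)$. We claim that
\begin{equation}\label{F:equi}
\lim_{j\to\infty}J_j(\Psi)=c_2\int\Psi(x)\,|D_H(x)|^{1/2}dx.
\end{equation}

The map $H\to T_H/W$ is a submersion along Steinberg's section. On $\Omega_0$ the measure $|D_H|^{1/2}dx$ is bounded by a smooth positive measure, since the Jacobian of $T_H\to T_H/W$ is the Weyl denominator up to a character. So there is an $A_H(O_v)$-invariant test function $h_0\ge0$ with $\SO(-,h_0)\ge|\Psi|$.

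Let $\Omega$ be a compact open $A_H(O_v)$-stable neighborhood of $\Omega_0-\fc(F)$. The function $\Psi\cdot(1-1_\Omega)$ lies in $C_c^\infty(\fc(F))$. It is therefore of the form $\SO(-,h_v)$, and satisfies \eqref{F:equi} by \eqref{F:lim}. Let $h_\Omega$ be the restriction of $h_0$ to the preimage of $\Omega$. Since $m(x)>0$, the last assertion of Lemma \ref{L:geom} gives
$$\limsup_{j\to\infty}|J_j(\Psi\cdot1_\Omega)|\le c_3\int h_\Omega.$$
The elements of $H(F)$ which are not regular for $G$ form a null set. So the right side tends to zero as $\Omega$ shrinks, and \eqref{F:equi} follows.

By Lemma \ref{L:geom} and \eqref{F:Weyl}, we conclude that $I(f^{(j)})$ tends to $c_4\Lambda(f_v)$, where $c_4\ne0$ is independent of $f_v$. On the other hand,
$$I(f^{(j)})=\sum_\Pi a_{\rm disc}(\Pi)\cdot z(\Pi)^j\cdot\prod_{u\nmid\infty}\Tr\,\Pi_u(f_u).$$
The sum of the terms with $|z(\Pi)|<1$ tends to zero. The other terms form a finite sum $\sum_ib_iz_i^j$, with distinct $z_i$ of absolute value at least $1$. Such a sum converges only if $b_i=0$ whenever $z_i\ne1$. Hence
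$$c_4\Lambda(f_v)=\sum_{z(\Pi)=1}a_{\rm disc}(\Pi)\prod_{u\nmid\infty}\Tr\,\Pi_u(f_u),$$
and this sum is finite for each level of $f_v$.

Collect the terms according to $\Pi_v$, keeping those trivial on $\s(\iota A_H(O_v))$. By averaging over this group, the resulting identity holds for all $f_v$. Since $\Lambda$ is $Z_1$-invariant, linear independence of characters shows that only representations trivial on $Z_1$ occur.
\end{proof}

\section{The character of $\Theta$}\label{S:char}

\begin{proof}[Proof of Theorem \ref{T:C}]
We show by induction on $|\Delta|$ that $\Lambda_G=\Tr\,\Theta$ and $r_0(\Theta)=i(\chi_0)$.

If $G=T$, then $\Lambda_T$ equals $N|N|^{-1/2}\chi_0$ on $Z(\wt T)$ and vanishes elsewhere. This is the character of $i(\chi_0)$. Now let $G\ne T$, and write $\Lambda_G=\sum a(\pi)\Tr\,\pi$ as in Proposition \ref{P:exp}.

\emph{Jacquet modules.} Let $P$ be a proper standard parabolic subgroup with Levi factor $M$, and let $P_H\supset M_H$ be the corresponding subgroups of $H$. If $\iota x$ is the image of an element of $\wt M^-$, then
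$$|D_H(x)|^{1/2}=|D_{M_H}(x)|^{1/2}\,\delta_{P_H}(x)^{-1/2}.$$
Through $\iota$ we view $\delta_{P_H}$ as a positive character of $M(F)$. By (B), Lemma \ref{L:Levi} and the induction hypothesis,
\begin{equation}\label{F:Jac}
\sum_\pi a(\pi)\,\Tr\,r_P(\pi)=\Tr\,(\Theta_M\otimes\delta_{P_H}^{-1/2})
\end{equation}
on every test function supported in $\wt M^-$. Indeed, conjugation $\wt G\times\wt M^-\to\wt G$ is a submersion, so every such function is obtained by descent from a test function on $\wt G$.

An arbitrary test function on $\wt M$ is moved into $\wt M^-$ by all large powers of a suitable central element. The left side of \eqref{F:Jac} is a finite sum at each level, by Jacquet's lemma. So both sides are finite sums of geometric progressions in the exponent. It follows that \eqref{F:Jac} holds on all of $\wt M$.

For $M=T$ we obtain $\sum a(\pi)r_0(\pi)=i(\chi_0)$. The subquotients of $I(\chi_0)$ have nonzero disjoint Jacquet modules. Therefore $a(\Theta)=1$, $r_0(\Theta)=i(\chi_0)$, and $a(\pi)=0$ for the other subquotients. Thus
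\begin{equation}\label{F:E}
\Lambda_G=\Tr\,\Theta+\sum_\theta\Tr\,E_\theta,
\end{equation}
where $\theta$ runs over the other cuspidal supports and $E_\theta$ is a virtual representation with support $\theta$. By \eqref{F:Jac}, all proper Jacquet modules of each $E_\theta$ vanish.

\emph{The elliptic set.} Let
\begin{equation}\label{F:St}
{\rm St}=\sum_P(-1)^{|\Delta_M|}\,i_P\,r_P(\Theta),
\end{equation}
where $P$ runs over all standard parabolic subgroups. This is the Aubert dual of $\Theta$. It is irreducible \cite{BJ}, and its Jacquet module is the conjugate of $i(\chi_0)$ by the longest Weyl element. So it is square-integrable by Casselman's criterion \cite[\S2]{Li2}. On the elliptic set $\Tr\,{\rm St}=\pm\Tr\,\Theta$, and (D) gives $\angb{\Tr\,\Theta}{\Tr\,\Theta}=1$.

Evaluate \eqref{F:E} on a pseudo-coefficient of ${\rm St}$. The $E_\theta$ do not contribute, so $\angb{\Lambda_G}{\Tr\,\Theta}=1$. By Proposition \ref{P:norm}, the function $\Lambda_G-\Tr\,\Theta$ has elliptic norm zero. It therefore vanishes on the regular elliptic set.

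\emph{Conclusion.} Suppose that some $E_\theta$ is nonzero. By (E) and (C) there is a test function $\varphi$ with $\Tr\,E_\theta(\varphi)\ne0$, whose traces vanish on the other cuspidal supports and whose non-elliptic orbital integrals vanish. Weyl's integration formula gives $(\Lambda_G-\Tr\,\Theta)(\varphi)=0$. This contradicts \eqref{F:E}.
\end{proof}

\section{On the dimension of $\Wh(\Theta(\chi))$}\label{S:wh}

\subsection{Full covers}
Let the cover be full. As the center is connected, there is one $T(F)$-orbit of non-degenerate characters and one regular nilpotent orbit. Fix a regular $\xi\in{\rm Lie}(T)(F)$, and let $t_j$ be the lift near $1$ of $\exp(p^{2j}\xi)$.

By (A) and the homogeneity of nilpotent orbital integrals, $|D_G(t_j)|^{1/2}\Tr\,\pi(t_j)$ tends to a constant times $\dim\Wh(\pi)$, where the constant does not depend on $\pi$. Taking $\pi=I(\chi)$, the induced character formula and \eqref{F:dim} show that this constant is $|W|$.

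For large $j$ we have $t_j=\s(\iota x_j)$ with $x_j\to1$. Theorem \ref{T:C} and Lemma \ref{L:Levi} give
$$|D_G(t_j)|^{1/2}\,\Tr\,\Theta(t_j)=|N|^{-1/2}\sum_{\zeta\in C}|D_H(x_j\zeta)|^{1/2}.$$
Passing to the limit, we obtain
\begin{equation}\label{F:full}
\dim\Wh(\Theta)=\frac{|N|^{-1/2}}{|W|}\sum_{\zeta\in C}\ \prod_{\alpha>0}|1-\alpha_H(\zeta)|.
\end{equation}
Since $C\to\msc Z$ is onto, this is \eqref{F:A}.

\subsection{General covers}
\begin{proof}[Proof of Theorem \ref{T:A}]
For $\pi$ of finite length with $r_0(\pi)\ne0$, let $\omega(\pi)$ be the mean over $\psi$ of $\dim\Wh(\pi)$, divided by $\dim r_0(\pi)$. Put
$$V=\frac1{|W|\cdot|\msc Z|}\sum_{\zeta\in\msc Z}\ \prod_{\alpha>0}|1-\alpha_H(\zeta)|.$$
By \eqref{F:dim} it suffices to show that $r_0(\Theta(\chi))=i(\chi)$ and $\omega(\Theta(\chi))=V$.

Let $\wt G_{sc}$ be the pull-back of $\wt G$ to the simply-connected cover of $G_\der$. By Clifford theory, the pull-back of an irreducible $\pi$ to $\wt G_{sc}$ is a finite sum of $T(F)$-conjugates of one irreducible $\pi'$. Conjugation by $T(F)$ permutes the characters $\psi$, so $\omega(\pi)=\omega(\pi')$.

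First let $G$ be semisimple and simply-connected. Apply the preceding paragraph to the theta representation $\Theta_+$ of the full cover in Lemma \ref{L:plus}. Its Jacquet module is $i(\chi_0)$. By Lemma \ref{L:full}(ii), the character of $i(\chi_0)$ restricted to $\wt T$ is supported on the group generated by $\mu_n$ and the $\wt h_\alpha(a^{n_\alpha})$, $\alpha\in\Delta$. Hence $i(\chi_0)|_{\wt T}$ contains $i(\chi)$ if and only if $\chi$ is exceptional.

So every $\Theta(\chi)$ is a summand of $\Theta_+|_{\wt G}$, and its Jacquet module has only exceptional constituents. Since $\chi$ is the only exceptional character in its Weyl orbit, $r_0(\Theta(\chi))=i(\chi)$. Moreover $\omega(\Theta(\chi))=\omega(\Theta_+)=V$ by \eqref{F:full}.

Now let $G$ be arbitrary. Being exceptional is a condition on the pull-back to $\wt G_{sc}$. So some summand $\pi'$ of the pull-back of $\Theta(\chi)$ has an exceptional constituent in its Jacquet module, and is a theta representation. Thus $\omega(\Theta(\chi))=V$. All constituents of $r_0(\Theta(\chi))$ are then exceptional, so $r_0(\Theta(\chi))=i(\chi)$.

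Finally, if $G$ has connected center, then $T(F)$ acts transitively on the characters $\psi$.
\end{proof}

\subsection{Covers of degree $h+1$ and of degree $p$}
\begin{proof}[Proof of Corollary \ref{C:B}]
Every bad prime divides $h$, as does every prime dividing $|Z(G)|$ or some $Q(\alpha^\vee)$. In both cases $n$ is prime to $h$. Hence $Y_H=nY$, $N=n^r$ and $\msc Z\simeq T[n]$.

The center $Z(\wt T)$ is generated by $\mu_n$ and the $\wt h_\alpha(a^n)$, so there is only one exceptional character. Thus $\Theta$ is stable under the torus of $G_+$, and $\dim\Wh(\Theta)$ does not depend on $\psi$. The group $W$ acts freely on the regular points of $T$. Theorem \ref{T:A} therefore becomes
\begin{equation}\label{F:Ver}
\dim\Wh(\Theta)=\sum_{\zeta\in T[n]_{\rm reg}/W}\left|\frac{D_G(\zeta)}{n^r}\right|^{1/2}.
\end{equation}
The number of terms is $\prod_i(n-e_i)/(e_i+1)$, see \cite[\S7]{Ha}.

If $n=p$, each of the $rh$ factors of $D_G(\zeta)$ has absolute value $|p|^{1/(p-1)}$. This gives (ii).

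If $n=h+1$, there is exactly one term, because the numbers $h-e_i$ are again the exponents. Let $\rho$ be the half sum of the positive roots. By Weyl's denominator formula,
$$\sum_{\zeta\in T[n]}D_G(\zeta)=\sum_{w,w'\in W}{\rm sgn}(ww')\sum_{\zeta\in T[n]}(w\rho-w'\rho)(\zeta).$$
The inner sum vanishes unless $w\rho-w'\rho\in nX\cap\Z\Phi=n\Z\Phi$. This forces $w=w'$, as $0<\angb{\alpha^\vee}{\rho}<n$ for all $\alpha>0$. So the total is $n^r|W|$. Hence $D_G(\zeta)=n^r$ on the unique regular orbit, which gives (i).
\end{proof}

\section{Two remarks}

\subsection{Comparison with the tame case}
If $p\nmid n$, each regular $\zeta$ contributes $1$ to the sum in \eqref{F:full}. The dimension is then the number of free $W$-orbits in $\msc X$. All stabilizers are reflection groups, so this is the multiplicity of the sign character in $\sigma^{\msc X}$, in agreement with \cite{KP1,Ga1,Ga2}.

For $p\mid n$ the tame formula does not survive even as a proportion of $\dim\Wh(I(\chi))$. For the five-fold cover of ${\rm SL}_2$, the Whittaker dimensions of $\Theta$ and $I(\chi)$ are $2$ and $5$ in the tame case. Over $\Q_5(\mu_5)$ they are $10$ and $125$.

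The sum \eqref{F:Ver} has the shape of the Verlinde formula $\sum_\zeta(D_G(\zeta)/n^r)^{1-g}$ for a surface of genus $g$. Since $|p|_F=p^{-[F:\Q_p]}$, the role of $2-2g$ is played by the Euler characteristic $-[F:\Q_p]$ of $F$. We offer this only as an analogy.

\subsection{Other constituents}
Parabolic induction preserves the mean Whittaker dimension. So Theorem \ref{T:A} applies to every linear combination of representations induced from theta representations of Levi subgroups. For example, for a full cover, \eqref{F:St} gives
$$\dim\Wh({\rm St})=N|N|^{-1/2}\sum_{J\subset\Delta}(-1)^{|J|}V_J,$$
where $V_J$ is the number $V$ for the Levi subgroup with simple roots $J$.

Two questions for $p\mid n$ are not settled here. One is the dependence on $\psi$ when the center is disconnected. The other is the Whittaker dimension of the individual summands of a reducible unitary principal series, which are the representations studied for tame covers in \cite{Ga3}.

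\end{document}
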